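\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\tO}{\tilde O}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\cost}{\operatorname{cost}}

\title{An Exact Path-Reporting Distance Oracle with Subquadratic Size\\ and Sublinear Query Time for Sparse Weighted Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Elkin and Pettie \cite{EP16} gave path-reporting distance oracles for sparse weighted graphs with linear size, query time $n^\epsilon$ and constant stretch. Other oracles bring the stretch close to $1$ with subquadratic size and sublinear query time, but their savings vanish as the stretch tends to $1$. For \emph{exact} distances in a weighted graph with $O(n)$ edges, no oracle was known to improve polynomially both on the size of the full distance table and on the query time of Dijkstra's algorithm.

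In this paper we devise such an oracle. For every directed graph with $n$ vertices, $m\ge n$ edges, \emph{arbitrary real weights} and no negative cycle, it has size $O(m+n^{2-c})$ and worst-case query time $O(m/n^{c})$, where $c=10^{-6}$. It returns the exact distance, and it reports a shortest path in additional time proportional to the number of its edges.

For undirected graphs of any density we obtain an oracle with truly subquadratic size and truly sublinear query time whose error is at most twice the weight of one edge of a shortest path. In unweighted graphs this is additive stretch $2$, which is the best possible.

Our main tool is a bound on landmark-guided search that holds in every graph: with $r$ random landmarks, a search from a random source scans at most $m/(r+1)$ edges in expectation. We combine it with a data structure for thin matrix products due to Alman and Vassilevska Williams.
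\end{abstract}

\section{Introduction}

\subsection{Exact Distance Oracles for Sparse Graphs}

A \emph{distance oracle} for a weighted graph $G=(V,E,\omega)$ is a data structure that receives two vertices $u,v$ and returns an estimate of the distance $d(u,v)$. It is \emph{path-reporting} if it can also output a path of the estimated length. An oracle is judged by its size, its query time\footnote{As is customary, the stated query time leaves out the $O(|\Pi|)$ time needed to output a path $\Pi$.} and its stretch, which is the worst ratio between the estimate and the distance. An oracle of stretch $1$ is \emph{exact}.

For dense graphs a counting argument shows that stretch below $3$ costs $\Omega(n^2)$ bits \cite{TZ05}. For graphs with $m=O(n)$ edges counting gives nothing, since the graph itself is an exact oracle of linear size. The whole difficulty lies in the query time. There are two obvious solutions. One stores all $n^2$ distances. The other stores only $G$ and spends $\tO(n)$ time on each query.

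Much is known between these extremes if approximation is allowed. Agarwal, Godfrey and Har-Peled \cite{AGHP11} gave linear-size oracles for sparse undirected graphs with constant stretch and query time $n^\epsilon$. Elkin and Pettie \cite{EP16} obtained a path-reporting counterpart, and made it the core of their oracles for general graphs. Porat and Roditty \cite{PR13}, Agarwal and Godfrey \cite{AG13} and Agarwal \cite{A14} reached stretch below $2$. For example, the oracle of \cite{A14} has stretch $1+1/k$, size $\tO(n^2/\alpha)$ and query time $O(\alpha^k)$ on sparse graphs, for constant $k$ and a parameter $\alpha$. In these results the polynomial saving disappears as the stretch approaches $1$. The one exact oracle in \cite{EP16} serves a set of $P$ pairs fixed in advance, and its size is $O(n+P^2)$.

It is therefore natural to ask whether sparse weighted graphs have exact oracles with size $n^{2-\Omega(1)}$ and query time $n^{1-\Omega(1)}$. The expected answer has been negative. Indeed, it was conjectured that no such oracle exists even for directed reachability \cite{P11,GKLP17}.

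We answer the question affirmatively, for directed graphs with arbitrary real weights. Our oracle (Theorem~\ref{thm:main}) is exact and path-reporting, and has
\[
\text{size } O(m+n^{2-c}) \qquad\text{and worst-case query time } O(m/n^{c}),\qquad c=10^{-6}.
\]
Neither bound depends on the magnitude of the weights, on the number of edges in shortest paths, or on any structural property of the graph. For $m=O(n)$ the size is $O(n^{2-c})$ and the query time is $O(n^{1-c})$. To the best of our knowledge, no polynomial improvement of this kind was known even for undirected graphs with polynomially bounded integer weights. The constant $c$ is very small, and the oracle is not meant to be practical.

The construction takes $O(n^3)$ expected time. A variant (Theorem~\ref{thm:fast}) is built in truly subquadratic time on sparse graphs with non-negative weights. Its query time is $O(m/n^c)$ in expectation over a random source.

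\subsection{Distance Oracles with Additive Stretch for General Graphs}

Elkin and Pettie \cite{EP16} also studied oracles with stretch $(\alpha,\beta)$ for unweighted graphs, that is, oracles whose estimate is at most $\alpha\cdot d(u,v)+\beta$. Bil\`o et al.\ \cite{BCC24} achieved stretch $(1+\epsilon,2)$ with subquadratic size and sublinear query time. Here too the saving in the exponent vanishes with $\epsilon$.

Our exact oracle removes the multiplicative error (Corollary~\ref{cor:additive}). Every undirected graph with non-negative weights has a path-reporting oracle with size $O(n^{2-c/3})$ and query time $O(n^{1-c/3})$ whose estimate is at most $d(u,v)+2W(u,v)$. Here $W(u,v)$ is the largest edge weight on a shortest $u$--$v$ path.

\subsection{A Landmark Search for Arbitrary Graphs}

Landmarks are normally used in distance oracles to produce \emph{upper} bounds of the form $d(u,x)+d(x,v)$. We use them for \emph{lower} bounds, as in the ALT heuristic of Goldberg and Harrelson \cite{GH05}. Given landmarks $x_1,\dots,x_r$ and a target $v$, the quantity
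\[
h(w)=\max_i\,\bigl(d(x_i,v)-d(x_i,w)\bigr)
\]
is at most $d(w,v)$, and it can guide an $A^*$ search \cite{HNR68} from $u$.

We show that, with a suitable stopping rule, the search scans $w$ only if $d(u,v)-d(u,w)>h(w)$. In other words, $u$ has to beat all the landmarks in a contest determined by $w$ and $v$. If $u$ is as random as the landmarks, this happens with probability at most $1/(r+1)$. So on average the search sees a $1/r$ fraction of the graph. The pairs for which it sees much more are few, and their answers can be stored.

This alone gains nothing, because each evaluation of $h$ takes $r$ steps. The second ingredient evaluates $h$ in $\tO(r^{0.8})$ time using subquadratic space. We obtain it by a reduction to inner products of short integer vectors. For those we use a data structure of Alman and Vassilevska Williams \cite{AV26}, who developed it from an identity of Sch\"onhage \cite{S81} and from Coppersmith's rectangular matrix multiplication \cite{C82}. We claim no novelty for that data structure. We need it in a range of parameters where the saving in size exceeds the query time, so we prove it in full.

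\subsection{Related Work}

The tradeoff of \cite{EP16} for general graphs was improved by Elkin and Shabat \cite{ES23} and by Chechik and Zhang \cite{CZ24}. Better approximate oracles for sparse graphs were recently given by Chechik, Lifshitz, Kadria and Roditty \cite{CLKR26}.

The cell-probe lower bound of \cite{SVY09} and the conditional lower bound of \cite{PR10} concern much smaller query times than ours. Hub labels for sparse graphs need size $n^{1-o(1)}$ \cite{KUZ19}, and there is evidence that general labeling schemes do too \cite{KUZ19,KKR26}. Our query algorithm explores the graph, so these bounds do not apply to it.

Our analysis of the search is a symmetry argument in the style of Clarkson and Shor \cite{CS89}. Searches pruned by distances to sampled vertices also appear in approximation algorithms for directed girth \cite{CLRS20}. The reduction in Section~\ref{sec:diff} uses Fredman's trick \cite{F76} and isolation by random subsets \cite{VV86}. It is modeled on the reductions of Chan, Vassilevska Williams and Xu \cite{CVX22} from real-valued problems to triangle problems.

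\subsection{Structure of the Paper}

Section~\ref{sec:diff} describes an oracle for the largest coordinate difference between two stored vectors. Section~\ref{sec:basic} describes and analyzes the landmark search. Section~\ref{sec:main} combines the two into our exact oracle and derives the additive oracle for dense graphs. The data structure for thin products is in Appendix~\ref{sec:missing}.

\section{Preliminaries}
\label{sec:prel}

We write $[k]=\{1,\dots,k\}$. The notation $\tO$ hides factors polylogarithmic in $n$, and ``whp'' means with probability $1-O(1/n)$. We assume that $n$ exceeds a sufficiently large constant.

Size is measured in words. A word holds an $O(\log n)$-bit integer or a real number, and real numbers are only added, subtracted and compared. For polynomially bounded integer weights this is the usual word RAM.

The input is a directed graph without loops, parallel edges or negative cycles. We assume $m\ge n$; otherwise $m$ should be read as $n$. An undirected graph with non-negative weights is treated as a directed graph with two opposite copies of each edge.

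We first normalize the graph. Fix a directed cycle through all the vertices, and add those of its edges that are missing as \emph{dummy} edges. This at most doubles $m$. Give each original edge $e$ the weight $(0,\omega(e),\rho(e))$ and each dummy edge the weight $(1,0,\rho(e))$, where the $\rho(e)$ are independent and uniform in $[n^5]$. Triples are added coordinatewise and compared lexicographically.

The new graph is strongly connected, and each of its cycles has positive weight. The isolation lemma \cite{MVV87} states that if the elements of an $m$-element set get independent uniform weights in $[M]$, then any fixed nonempty family of subsets has a unique lightest member with probability at least $1-m/M$. Apply it, for each pair $(u,v)$, to the $u$--$v$ paths that are optimal in the first two coordinates. It follows that whp every pair has a unique shortest path, which we denote by $\Pi(u,v)$.

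From now on $\omega$ and $d$ refer to the new weights. The vertex $v$ is reachable from $u$ in the input graph if and only if the first coordinate of $d(u,v)$ is $0$. In that case the second coordinate is the original distance, and $\Pi(u,v)$ is a shortest path of the input graph.

\section{An Oracle for the Largest Coordinate Difference}
\label{sec:diff}

Suppose that each of the $n$ vertices $v$ has a vector $(a_1(v),\dots,a_r(v))$ of weights, where $2\le r\le n^{1/45000}$. Given a pair $(w,v)$, we want an index $i$ that maximizes
\[
\Delta_i=a_i(v)-a_i(w).
\]
We rely on the following lemma, whose construction comes from \cite{AV26}. Its proof is in Appendix~\ref{sec:missing}.

\begin{lemma}
\label{lem:thin}
Let $X,Y$ be $n\times D$ integer matrices with entries polynomially bounded in $n$, where $n\ge D^{20000}$. In time $\tO(n^2/D^{0.55})$ one can build a data structure of size $\tO(n^2/D^{0.55})$ that returns the inner product $\langle X_w,Y_v\rangle$ of any row of $X$ with any row of $Y$ in time $\tO(D^{0.4})$.
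\end{lemma}

We say that $i$ \emph{beats} $j$ for the pair $(w,v)$ if $\Delta_i>\Delta_j$. This is equivalent to
\[
a_i(v)-a_j(v)>a_i(w)-a_j(w),
\]
in which each side depends on one vertex only. Let $\rk_{j,i}(v)$ be the number of vertices $v'$ with $a_i(v')-a_j(v')<a_i(v)-a_j(v)$, written with $b=\lceil\log_2 n\rceil$ bits. Then $i$ beats $j$ if and only if $\rk_{j,i}(v)>\rk_{j,i}(w)$.

Fix an index $j$, called the \emph{pivot}. A \emph{token} is a pair $(i,s)$ in which $i\in[r]$ and $s$ is a binary string with fewer than $b$ bits. Define
\begin{align*}
U_j(w)&=\{(i,s): s0\text{ is a prefix of }\rk_{j,i}(w)\},\\
U'_j(v)&=\{(i,s): s1\text{ is a prefix of }\rk_{j,i}(v)\}.
\end{align*}
Each of these sets has at most $rb$ tokens. Two numbers are compared at the first bit in which they differ. Hence $U_j(w)\cap U'_j(v)$ contains exactly one token with index $i$ if $i$ beats $j$, and none otherwise.

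Set $D=2(rb)^2$. Then $D^{20000}=\tO(n^{8/9})\le n$. A \emph{trial} with pivot $j$ and exponent $e$ is defined as follows. Put each index into a set $Z$ independently with probability $2^{-e}$. Independently, choose a uniformly random function $f$ from tokens to $[D]$. For $k\in[D]$ let
\[
X[w,k]=\sum_{\substack{(i,s)\in U_j(w)\\ i\in Z,\ f(i,s)=k}} i,
\qquad
Y[v,k]=\bigl|\{(i,s)\in U'_j(v): f(i,s)=k\}\bigr|.
\]
Our oracle performs $\lceil128\ln n\rceil$ independent trials for every pivot $j$ and every $e\in[\lceil\log_2 r\rceil+1]$. For each trial it stores the data structure of Lemma~\ref{lem:thin} for $X$ and $Y$. It also stores the input vectors.

\begin{lemma}
\label{lem:half}
Whp the following holds for all $w,v,j$. If exactly $k\ge1$ indices beat $j$ for $(w,v)$, then in some trial with pivot $j$ the number $\langle X_w,Y_v\rangle$ is an index that beats $j$ and is itself beaten by fewer than $k/2$ indices.
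\end{lemma}

\begin{proof}
Let $I$ be the set of indices that beat $j$. Let $I^*$ consist of the $\lceil k/2\rceil$ members of $I$ with the largest $\Delta_i$, with ties broken arbitrarily. Each member of $I^*$ is beaten by at most $\lceil k/2\rceil-1<k/2$ indices. Consider a trial whose exponent satisfies $2k\le2^e<4k$.

The probability that $f(\alpha)=f(\beta)$ for two distinct tokens $\alpha\in U_j(w)$ and $\beta\in U'_j(v)$ is at most $(rb)^2/D=1/2$. If there is no such collision, then $\langle X_w,Y_v\rangle=\sum_{i\in I\cap Z}i$.

For each $i\in I$ we have
\[
\Pr[I\cap Z=\{i\}]=2^{-e}(1-2^{-e})^{k-1}\ge \frac1{8k}.
\]
So $I\cap Z$ is a single member of $I^*$ with probability at least $1/16$. Since $Z$ and $f$ are independent, the trial succeeds with probability at least $1/32$. All the trials with this exponent fail with probability at most $n^{-4}$, and there are at most $n^3$ triples $(w,v,j)$.
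\end{proof}

The query algorithm starts with the pivot $j=1$. It retrieves $\langle X_w,Y_v\rangle$ from all $O(\log^2n)$ trials with pivot $j$. Among the retrieved numbers that lie in $[r]$, it finds an index $i$ with the largest $\Delta_i$, using the stored vectors. If $i$ beats $j$, it repeats with pivot $i$. Otherwise, or if no number lies in $[r]$, it returns $j$.

By Lemma~\ref{lem:half}, each round at least halves the number of indices that beat the pivot, and the algorithm stops only when this number is zero. So there are $O(\log r)$ rounds, and the query time is $\tO(D^{0.4})=\tO(r^{0.8})$.

There are $\tO(r)$ trials. Their total size and construction time are $\tO(r\cdot n^2/D^{0.55})=\tO(n^2/r^{0.1})$. This dominates the $\tO(nr^3)$ time needed to compute the ranks and to write down the matrices. We have proved the following.

\begin{theorem}
\label{thm:diff}
For $2\le r\le n^{1/45000}$ one can build in time $\tO(n^2/r^{0.1})$ an oracle of size $\tO(n^2/r^{0.1})$ with the following property. Whp, for every pair $(w,v)$, it returns an index maximizing $a_i(v)-a_i(w)$ in time $\tO(r^{0.8})$.
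\end{theorem}

\section{A Basic Exact Oracle}
\label{sec:basic}

The basic oracle samples landmarks $x_1,\dots,x_r$ from $V$ uniformly and independently, with repetition. For each $i$ it stores the distances $d(x_i,\cdot)$ and the shortest-path tree $T_i$ rooted at $x_i$. The tree is stored with parent pointers and preorder intervals, so ancestry can be tested in constant time. The oracle also stores $G$. Its size is $O(m+nr)$.

Fix a target $v$, and let
\[
h(w)=\max_{i\in[r]}\bigl(d(x_i,v)-d(x_i,w)\bigr).
\]
For every edge $(w,w')$ and every $i$ we have $d(x_i,w')\le d(x_i,w)+\omega(w,w')$. Therefore
\begin{equation}
\label{eq:cons}
h(w)\le\omega(w,w')+h(w').
\end{equation}
Since $h(v)=0$, summing (\ref{eq:cons}) along $\Pi(w,v)$ gives $h(w)\le d(w,v)$. We call $w$ \emph{tight} if $h(w)=d(w,v)$. In particular, $v$ is tight.

Suppose that $i$ attains the maximum in $h(w)$. Then $w$ is tight if and only if $d(x_i,v)=d(x_i,w)+d(w,v)$. Shortest paths are unique, so this holds if and only if $w$ is an ancestor of $v$ in $T_i$ (we count $v$ as its own ancestor). Thus, once we know a maximizing index, we can compute $h(w)$ and test tightness in constant time. If $w$ is tight, we can also read $\Pi(w,v)$ from $T_i$.

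Given a query $(u,v)$, the algorithm runs Dijkstra's algorithm from $u$ with the weights $\omega(w,w')+h(w')-h(w)$, which are non-negative by (\ref{eq:cons}). Equivalently, the key of a vertex $w$ in the queue is $g(w)+h(w)$, where $g(w)$ is the length of the best $u$--$w$ path found so far. \emph{Among vertices of equal key, tight vertices are extracted first.}

When a vertex that is not tight is extracted, it is \emph{scanned}: its outgoing edges are relaxed. When a tight vertex $z$ is extracted, the search stops. It returns the distance $g(z)+h(z)$ and, if asked, the path it found from $u$ to $z$ followed by $\Pi(z,v)$.

The stopping rule and the tie-breaking rule are both needed. Many vertices may have key exactly $d(u,v)$, even for generic weights, and the analysis applies only to vertices whose key is strictly smaller. Define
\[
S(u,v)=\{w: d(u,w)+h(w)<d(u,v)\},\qquad
\cost(u,v)=\sum_{w\in S(u,v)}\operatorname{outdeg}(w).
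\]

\begin{lemma}
\label{lem:search}
The search returns $d(u,v)$ and $\Pi(u,v)$. Every vertex that it scans belongs to $S(u,v)$.
\end{lemma}

\begin{proof}
As always in Dijkstra's algorithm, an extracted vertex $w$ has $g(w)=d(u,w)$. Let $z^*$ be the first tight vertex on $\Pi(u,v)$.

Consider the moment just before an extraction. No tight vertex has been extracted so far. Hence the first unextracted vertex $y$ on $\Pi(u,v)$ is $z^*$ or precedes it. Either $y=u$ or the predecessor of $y$ on the path has been scanned, so $y$ is in the queue with $g(y)=d(u,y)$. If $y\ne z^*$, then its key is less than $d(u,y)+d(y,v)=d(u,v)$. If $y=z^*$, then its key equals $d(u,v)$ and $y$ is tight.

It follows that the vertex extracted next has key at most $d(u,v)$, and that it is tight if its key equals $d(u,v)$. So an extracted vertex that is not tight lies in $S(u,v)$. The queue never empties before a tight vertex $z$ is extracted, and this vertex satisfies $d(u,z)+d(z,v)\le d(u,v)$. Equality must hold, so $z$ lies on $\Pi(u,v)$ and the output is correct.
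\end{proof}

\begin{lemma}
\label{lem:sym}
Fix $v$, and let $u$ be uniform in $V$ and independent of the landmarks. Then $\mathbb E[\cost(u,v)]\le m/(r+1)$.
\end{lemma}

\begin{proof}
Fix a vertex $w$, and let $F(x)=d(x,v)-d(x,w)$. The function $F$ does not depend on $u$ or on the landmarks. By definition, $w\in S(u,v)$ if and only if $F(u)>F(x_i)$ for all $i\in[r]$.

The vertices $u,x_1,\dots,x_r$ are independent and identically distributed, and at most one of them has a strictly larger value of $F$ than all the others. Hence $\Pr[w\in S(u,v)]\le1/(r+1)$. Multiply by $\operatorname{outdeg}(w)$ and sum over $w$.
\end{proof}

The search evaluates $h$ only at $u$ and at the heads of relaxed edges. We keep its labels in a balanced search tree, so no array of length $n$ has to be initialized. The next theorem collects these facts.

\begin{theorem}
\label{thm:basic}
Suppose that for any $w,v$ an index maximizing $d(x_i,v)-d(x_i,w)$ can be found in time $\tau$. Then the basic oracle answers a query $(u,v)$ exactly, in time $O\bigl((1+\cost(u,v))(\tau+\log n)\bigr)$. For every $v$, the expectation of $\cost(u,v)$ over the landmarks and a uniformly random $u$ is at most $m/(r+1)$.
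\end{theorem}

With the obvious bound $\tau=O(r)$, the two factors of $r$ cancel. Next we use Theorem~\ref{thm:diff} to make $\tau$ polynomially smaller.

\section{Oracles with Sublinear Query Time}
\label{sec:main}

Throughout this section $r=\lfloor n^{1/45000}\rfloor$ and $c=10^{-6}$. Since $c<1/450000$, a saving of $r^{0.1}$ exceeds $n^c$ by more than any polylogarithmic factor.

\subsection{Construction of the Oracle}

The oracle has three parts. The first is the basic oracle with $r$ landmarks. The second is the oracle of Theorem~\ref{thm:diff} for the vectors $a_i(v)=d(x_i,v)$, which gives $\tau=\tO(r^{0.8})$.

The third part handles the expensive queries. Call a pair $(u,v)$ \emph{heavy} if $\cost(u,v)>m/r^{0.9}$, and \emph{light} otherwise. No pair $(v,v)$ is heavy: the triangle inequality gives $h(w)\ge-d(v,w)$, so $S(v,v)$ is empty. For every heavy pair we store $d(u,v)$ and the first edge of $\Pi(u,v)$. We keep this data in a static dictionary of linear size with constant worst-case lookup time \cite{FKS84}.

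\subsection{The Query Algorithm}

To find $d(u,v)$, we look the pair up in the dictionary. If it is not there, then it is light, and we run the search of Section~\ref{sec:basic}. By Theorem~\ref{thm:basic} this takes time
\[
\tO\bigl((1+m/r^{0.9})\cdot r^{0.8}\bigr)=\tO(m/r^{0.1})=O(m/n^c).
\]
The answer also tells us whether $v$ is reachable from $u$ in the input graph.

If it is reachable and a path is requested, we proceed as follows. As long as the current pair $(u,v)$ is heavy, we output its stored edge $(u,u')$ and replace $u$ by $u'$. Each such step takes constant time and outputs the next edge of the shortest path. Once the current pair is light, a single search reports all the rest of the path. The total time is $O(m/n^c+|\Pi(u,v)|)$.

\subsection{The Size of the Oracle}

By Lemma~\ref{lem:sym}, the sum of $\cost(u,v)$ over all pairs has expectation at most $n^2m/(r+1)$. So the expected number of heavy pairs is at most $n^2/r^{0.1}$, and with probability at least $1/2$ there are at most $2n^2/r^{0.1}$ of them. In that case the three parts have total size
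\[
O(m+nr)+\tO(n^2/r^{0.1})+O(n^2/r^{0.1})=O(m+n^{2-c}).
\]

The construction can verify its own random choices in $O(n^3)$ time. It computes all distances. It checks that shortest paths are unique, by checking that for all $u\ne v$ exactly one edge $(w,v)$ satisfies $d(u,w)+\omega(w,v)=d(u,v)$. It compares the answers of the second part with direct computation on all pairs. Finally, it computes $\cost(u,v)$ in $O(n)$ time per pair and counts the heavy pairs.

All the checks pass with probability at least $1/2-O(1/n)$, and we repeat the construction until they do. The resulting oracle makes no errors, and its query algorithm is deterministic.

\begin{theorem}
\label{thm:main}
Let $c=10^{-6}$. Every directed graph with $n$ vertices, $m\ge n$ edges, real weights and no negative cycle has an exact path-reporting distance oracle of size $O(m+n^{2-c})$. The oracle returns $d(u,v)$ in worst-case time $O(m/n^c)$, and a shortest path $\Pi$ in worst-case time $O(m/n^c+|\Pi|)$. It can be constructed in $O(n^3)$ expected time.

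In particular, graphs with $O(n)$ edges have exact oracles with size $O(n^{2-c})$ and query time $O(n^{1-c})$.
\end{theorem}

Only the dictionary and the verification need all the distances. Suppose that the weights are non-negative and that we omit both. Then the construction consists of $r$ runs of Dijkstra's algorithm and the construction of Theorem~\ref{thm:diff}.

Whp shortest paths are unique and the second part is correct, and then every answer is exact. Conditioning on this event at most doubles the expectation in Lemma~\ref{lem:sym}. So the expected query time from a random source is $\tO(m/r^{0.2})$. This gives the following variant.

\begin{theorem}
\label{thm:fast}
For a directed graph with non-negative real weights one can build, in time $O(m\cdot n^{1/40000}+n^{2-c})$, a path-reporting oracle of size $O(m+n^{2-c})$ that whp is exact on all pairs. Conditioned on this event, for every target $v$ and a uniformly random source $u$, its expected query time is $O(m/n^c)$.
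\end{theorem}

\subsection{An Oracle for Dense Graphs}

Now let $G$ be an undirected graph with non-negative weights and any number of edges. In this subsection $\omega$ and $d$ refer to the original weights. We use the standard separation into low and high degrees \cite{ACIM99}.

Set $k=\lceil n^{c/2}\rceil$. Let $H$ be the subgraph in which every vertex selects its $k$ lightest edges, or all its edges if it has fewer. By random sampling there is a set $L$ of $O((n/k)\log n)$ vertices such that every vertex of degree more than $k$ selects an edge leading to $L$.

We store the oracle of Theorem~\ref{thm:main} for $H$. We also store a shortest-path tree of $G$, with distances, from each vertex of $L$. Given $(u,v)$, we return the smaller of $d_H(u,v)$ and $\min_{x\in L}(d(u,x)+d(x,v))$, together with the corresponding path. (In the second case the path may repeat vertices.) Since $H$ has at most $nk$ edges, the size is $\tO(n^{2-c/2})$ and the query time is $\tO(n^{1-c/2})$.

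Fix a shortest $u$--$v$ path, and let $W(u,v)$ be its largest edge weight. If the path lies in $H$, the answer is exact. Otherwise it contains an edge $(y,z)$ that $y$ did not select. Then $y$ has a neighbor $x\in L$ with $\omega(y,x)\le\omega(y,z)$, and so $d(u,x)+d(x,v)\le d(u,v)+2\omega(y,z)$.

\begin{corollary}
\label{cor:additive}
Every undirected $n$-vertex graph with non-negative weights has a path-reporting oracle with size $O(n^{2-c/3})$ and query time $O(n^{1-c/3})$ whose estimate lies between $d(u,v)$ and $d(u,v)+2W(u,v)$. In particular, unweighted graphs have such oracles with stretch $(1,2)$.
\end{corollary}

The additive term cannot be reduced. An oracle with additive error below $2$ determines all the edges of an unweighted bipartite graph, so it needs $\Omega(n^2)$ bits.

We leave open whether sparse graphs have exact oracles with subquadratic size and query time $n^\epsilon$ for every $\epsilon>0$, or with near-linear size and truly sublinear query time.

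\appendix
\section{Missing Proofs}
\label{sec:missing}

Here we prove Lemma~\ref{lem:thin}. The method is that of \cite{AV26}, but no statement from that paper is assumed.

If $D$ is below a constant, it suffices to store $X$ and $Y$. Otherwise let $\mu$ be the least multiple of $10$ with $4^\mu\ge D$, and pad $X$ and $Y$ with zeros to $4^\mu$ columns. Set
\[
t=\mu/10,\qquad \ell=(9\cdot2^{11}+1)\mu=18433\mu .
\]
For large $D$ we have $4^\ell\le(4^{10}D)^{18433}\le D^{20000}\le n$. In particular $\ell=O(\log n)$, and all the integers below have $O(\log n)$ bits.

\paragraph{Sch\"onhage's identity.}
Take \emph{left} variables $y_1,y_2,y_3$ and $p_{ij}$, and \emph{right} variables $z_1,z_2,z_3$ and $q_{ij}$, where $i,j\in[2]$. Extend $p$ and $q$ to $3\times3$ arrays of linear forms by
\[
p_{3j}=-p_{1j}-p_{2j}\ \ (j\le2),\quad p_{i3}=0\ \ (i\le 3),\qquad
q_{i3}=-q_{i1}-q_{i2}\ \ (i\le2),\quad q_{3j}=0\ \ (j\le 3).
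\]
Every column of $p$ and every row of $q$ sums to zero. For the ten \emph{symbols} in $\Sigma=[3]^2\cup\{0\}$ define
\[
\phi_{ij}=y_i+p_{ij},\qquad \psi_{ij}=z_j+q_{ij},\qquad
\phi_0=-(y_1+y_2+y_3),\qquad \psi_0=z_1+z_2+z_3 .
\]
Expand $\sum_\sigma\phi_\sigma\psi_\sigma$. The terms $y_iz_j$ cancel against $\phi_0\psi_0$, and the mixed terms vanish because of the zero sums. Hence
\begin{equation}
\label{eq:sch}
\sum_{\sigma\in\Sigma}\phi_\sigma\psi_\sigma=\sum_{i,j\in[2]}p_{ij}q_{ij}.
\end{equation}

Name the seven variables on each side by the same seven \emph{letters}. The \emph{outer} letter $i\in[3]$ stands for $y_i$ or $z_i$. A set $J$ of four \emph{inner} letters stands for the $p_{ij}$ or the corresponding $q_{ij}$. Let $\phi_\sigma(\alpha)$ and $\psi_\sigma(\beta)$ denote the coefficients of the letters $\alpha$ and $\beta$; they lie in $\{0,\pm1\}$. We use two facts.
\begin{enumerate}
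\item[(a)] By (\ref{eq:sch}), $\sum_\sigma\phi_\sigma(\alpha)\psi_\sigma(\beta)$ is $1$ if $\alpha=\beta\in J$, and is $0$ otherwise.
\item[(b)] If $\alpha,\beta$ are outer, then $\phi_{ij}(\alpha)\psi_{ij}(\beta)$ is $1$ if $(\alpha,\beta)=(i,j)$, and is $0$ otherwise.
\end{enumerate}

\paragraph{Patterns.}
Let $A$ and $A'$ be integer arrays indexed by strings of $\ell$ letters. Assume that both vanish except on strings with exactly $\mu$ inner letters. Their \emph{encodings} are the arrays, indexed by $\sigma\in\Sigma^\ell$, given by
\[
\Phi(\sigma)=\sum_\alpha A[\alpha]\prod_{s=1}^{\ell}\phi_{\sigma_s}(\alpha_s),\qquad
\Psi(\sigma)=\sum_\beta A'[\beta]\prod_{s=1}^{\ell}\psi_{\sigma_s}(\beta_s).
\]
Each encoding can be computed in $O(\ell\cdot10^\ell)$ time by transforming one coordinate at a time.

A \emph{pattern} is a string $\pi\in(\Sigma\cup\{*\})^\ell$. Its value $\val(\pi)$ is the sum of $\Phi(\sigma)\Psi(\sigma)$ over all strings $\sigma$ obtained by replacing each star by a symbol. To \emph{expand} a pattern is to replace its leftmost star by each of the ten symbols in turn. The values of the ten resulting patterns add up to $\val(\pi)$.

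Let $Q\subseteq[\ell]$ have size $\mu$, and let $\mathbf i,\mathbf j\in[3]^{\ell-\mu}$. Let $\pi(Q,\mathbf i,\mathbf j)$ be the pattern that has stars on $Q$ and has the symbols $(\mathbf i_1,\mathbf j_1),(\mathbf i_2,\mathbf j_2),\dots$ on the other positions, in order. For $\mathbf e\in J^\mu$, let $(Q,\mathbf i,\mathbf e)$ be the string of letters that reads $\mathbf e$ on $Q$ and $\mathbf i$ elsewhere. We claim that
\begin{equation}
\label{eq:val}
\val\bigl(\pi(Q,\mathbf i,\mathbf j)\bigr)=\sum_{\mathbf e\in J^\mu}A[Q,\mathbf i,\mathbf e]\cdot A'[Q,\mathbf j,\mathbf e].
\end{equation}
Indeed, the coefficient of $A[\alpha]A'[\beta]$ on the left is a product over the $\ell$ positions. By (a), it vanishes unless $\alpha$ and $\beta$ agree and are inner on all of $Q$. Both strings have exactly $\mu$ inner letters, so they are then outer at every other position. By (b), the coefficient is $1$ if these outer letters are $\mathbf i$ and $\mathbf j$, and is $0$ otherwise. This proves (\ref{eq:val}).

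\paragraph{Tiles.}
Let $k=\bigl\lfloor\binom{\ell}{\mu}^{1/2}\bigr\rfloor$, and fix distinct $\mu$-element sets $Q_{fg}\subseteq[\ell]$ for $f,g\in[k]$. Let $B=k\cdot3^{\ell-\mu}$, and write $N_s=\binom{\ell}{s}9^{\ell-s}$. Then $N_\mu/4\le B^2\le N_\mu\le10^\ell$, and so $B\le n$.

Split the rows of $X$, and the rows of $Y$, into at most $2n/B$ \emph{bands} of $B$ rows, padding with zeros. Index the rows of a band by $[k]\times[3]^{\ell-\mu}$, and the columns by $J^\mu$. For a band of $X$ and for a band of $Y$, respectively, define
\[
A[Q_{fg},\mathbf i,\mathbf e]=X[(f,\mathbf i),\mathbf e],\qquad
A'[Q_{fg},\mathbf j,\mathbf e]=Y[(g,\mathbf j),\mathbf e]
\]
for all $f,g\in[k]$, and let all other entries be zero. Note that each array depends on one band only.

A \emph{tile} is a pair consisting of a band of $X$ and a band of $Y$. By (\ref{eq:val}), the inner product of the rows $(f,\mathbf i)$ and $(g,\mathbf j)$ of a tile equals $\val(\pi(Q_{fg},\mathbf i,\mathbf j))$, computed for that tile.

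\paragraph{What is stored.}
Call a pattern \emph{small} if at most $\mu-t$ of its positions hold a $0$ or a star, and all its zeros precede all its stars. We store:
\begin{itemize}
\item the encoding of every band;
\item the value of every small pattern, for every tile;
\item the sets $Q_{fg}$, and one table of size $11^\ell$ that numbers the small patterns.
\end{itemize}

For $s\le\mu$ we have $N_{s-1}/N_s=9s/(\ell-s+1)\le 9\mu/(\ell-\mu)=2^{-11}$. Hence the number of small patterns is at most
\[
\sum_{s\le\mu-t}(s+1)N_s\le2(\mu+1)\,2^{-11t}N_\mu\le8(\mu+1)\,2^{-1.1\mu}B^2 .
\]
There are at most $4n^2/B^2$ tiles, and $2^{1.1\mu}\ge D^{0.55}$. So the stored values take $\tO(n^2/D^{0.55})$ words.

They can be computed within the same time bound, in order of increasing number of stars. A pattern without stars needs one product of two entries of the encodings. Expanding a small pattern with stars gives ten small patterns with fewer stars.

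The remaining data is smaller. We have $10^\ell/B\le3^\mu(10/3)^\ell\le3.4^\ell$ and $n\ge4^\ell$. So all the encodings take $\tO(n\cdot3.4^\ell)=\tO(n^2\cdot0.85^\ell)$ time and space. The sets and the table take $\tO(n^2(11/16)^\ell)$. Both bounds are $\tO(n^2/D)$.

\paragraph{The query.}
To compute $\val(\pi(Q,\mathbf i,\mathbf j))$, expand the pattern recursively. Stop at a pattern as soon as one of the following holds.
\begin{itemize}
\item Exactly $t$ stars have been replaced by nonzero symbols. The pattern is then small, and its value is stored.
\item No star remains. The value is then the product of two entries of the stored encodings.
\end{itemize}
The answer is the sum of the values at the leaves of this recursion.

A leaf is determined by the positions of $Q$ that received nonzero symbols, of which there are at most $t$, and by these symbols. So the number of leaves is at most
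\[
\sum_{s\le t}\binom{\mu}{s}9^s\le81^t\sum_{s\le\mu}\binom{\mu}{s}9^{-s}
=\Bigl(81^{1/10}\cdot\tfrac{10}{9}\Bigr)^{\mu}\le1.73^\mu\le2^{0.8\mu}=O(D^{0.4}).
\]
Every internal node of the recursion has ten children, and every node is handled in $O(\ell)$ time. The query time is therefore $\tO(D^{0.4})$. \qed

\end{document}
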